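\documentclass[aps,groupedaddress,floatfix]{revtex4}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\begin{document}

\title{Gaussian energy fluctuations and self-averaging specific heat\\ in the critical random-bond Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the square-lattice Ising ferromagnet with weak independent random bonds on an $L\times L$ torus, at its critical temperature and at fixed disorder strength. Starting from the recently established convergence of its interfaces to SLE$_3$, and without using replicas, we prove that the distribution of the internal energy over samples becomes Gaussian as $L\to\infty$. Its width is $L$ times a slowly varying factor, which is at least a constant multiple of the mean specific heat per site and is $o(\ln L)$. We also prove that the variance of the specific heat per site tends to zero. The Gaussian law and the self-averaging had been predicted by the renormalization group for the singular parts of these quantities; here they are obtained for the full lattice observables. The predicted $\ln\ln L$ growth of the slowly varying factor is not proved.
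\end{abstract}

\maketitle

\section{Introduction}

No two samples of a disordered material are alike, and a continuous phase transition can amplify the differences between them. According to Harris \cite{Harris}, weak randomness in the couplings changes the critical behavior when the specific heat exponent $\alpha$ of the pure system is positive. Chayes, Chayes, Fisher and Spencer \cite{CCFS} turned a related argument into a rigorous bound on finite-size correlation lengths.

The same physics determines whether one large sample is representative of the ensemble. Away from criticality a sample consists of many nearly independent regions, so that extensive quantities are self-averaging and normally distributed. At the critical point the correlation length reaches the system size and this reasoning fails. Self-averaging can then be weakened or lost \cite{WD,AH}, and the shape of the distributions has to be found by other means.

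The two-dimensional Ising model, with $\alpha=0$, is the borderline case. Disorder is expected to reduce the divergence of its specific heat per site from $\ln L$ to $\ln\ln L$ \cite{DD}. Dotsenko, Holovatch, Dudka and Weigel \cite{DHDW} found that the singular part of its critical energy is Gaussian, with width $\sim L\ln\ln L$, whereas the specific heat is self-averaging. Their calculation uses an analytic continuation in replica numbers and a one-loop renormalization group, and it leaves open the role of the regular terms present on a lattice. Agrawal {\it et al.} \cite{Agrawal} have since extended it to the Baxter model and tested the first two moments of the energy numerically.

On the rigorous side, variance bounds \cite{WA} and central limit theorems \cite{Chatterjee} are known for free energies of disordered lattice systems. For the critical random-bond model, Mahfouf \cite{Mahfouf} proved conformal invariance when the disorder vanishes with the lattice spacing. At fixed weak disorder, recent preprints of OpenAI establish convergence of interfaces to the Schramm--Loewner curve SLE$_3$ \cite{OA1,OA2} and treat the second moment of spin correlations \cite{OA3}. To our knowledge the distributions of the critical energy and specific heat have not been controlled. Here we prove the Gaussian law and the self-averaging predicted in Ref.~\cite{DHDW}, with the interface theorem as the only input about the critical point. The idea is that a boundary at distance $r$ can shift the local energy only by $o(1/r)$, since otherwise the interface law would retain a dependence on the sample. No single length scale can then contribute appreciably to the fluctuations.

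Section~\ref{II} defines the model and states the input and the results. In Sec.~\ref{III} we estimate the influence of a distant boundary. The distribution of the energy is derived in Sec.~\ref{IV}, and the specific heat is treated in Sec.~\ref{V}. Section~\ref{VI} summarizes what has and has not been shown. A mixing estimate is proved in the Appendix.

\section{The model \label{II}}

The Hamiltonian is
\begin{equation}
H=-\sum_e J_e\,\varepsilon_e,\qquad \varepsilon_e=\sigma_x\sigma_y,\qquad J_e=1+\lambda\omega_e ,
\end{equation}
where $e=\{x,y\}$ runs over the bonds of the square lattice and $\sigma_x=\pm1$. The $\omega_e$ are independent, with a common bounded, nondegenerate law of mean zero, and $\lambda>0$ is small and fixed. The couplings $K_e=J_e/T$ lie in an interval $[K_-,K_+]$ with $K_->0$ and have variance $v>0$. We set $T=T_c$, the threshold of spontaneous magnetization. On the $L\times L$ torus the internal energy and the specific heat of a sample are
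\begin{equation}
E=-\sum_eJ_e\av{\varepsilon_e},\qquad
C=\frac{\partial E}{\partial T}=\sum_{e,f}K_eK_f\av{\varepsilon_e;\varepsilon_f},
\end{equation}
where the semicolon denotes a connected thermal correlation. An overline, $\Var$ and $\Cov$ refer to the disorder. We write $X^\circ=X-\overline X$ and $\|X\|_p=(\overline{|X|^p})^{1/p}$, and put
\begin{equation}
s_L=\|E^\circ\|_2,\qquad c_L=C/L^2 .
\end{equation}
The letter $A$ denotes positive constants, which may depend on the bond distribution and on $p$ but not on any length.

Let $\Lambda_r(x)=x+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$. A bond $e$ is located at its left or lower end $x_e$. Thus $e\in B$ means $x_e\in B$, and $\Lambda_r(e)=\Lambda_r(x_e)$. The thermal average in a region $V$ with the outside spins fixed to $\xi$ is $\av{\cdot}^\xi_V$, and
\begin{equation}
u_e(V)=\av{\varepsilon_e}^+_V,\qquad u_e(r)=u_e(\Lambda_r(e)).
\end{equation}
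We use the Markov property and the FKG inequality \cite{FKG}, including monotonicity in the boundary spins. We also use the Griffiths--Ginibre inequalities \cite{Ginibre}. These state that $\av{\varepsilon_e;\varepsilon_f}\ge0$ on the torus, that $u_e(V)$ increases with every coupling and decreases with $V$, and that
\begin{equation}\label{gin}
\av{\varepsilon_e}^\xi_V\le u_e(V)\quad\text{for every }\xi .
\end{equation}

The input is the following theorem, proved in Ref.~\cite{OA2} for $\omega_e=\pm1$ and in Ref.~\cite{OA1} for a general law. Take a bounded Jordan domain with two marked boundary points, magnified by a factor $r$ and approximated by deterministic lattice domains. Fix plus spins on one boundary arc and minus spins on the other. Let $\gamma$ be the interface joining the marked points, with ambiguous plaquettes resolved by a fixed local rule. There is $\lambda_0>0$, depending only on the law of $\omega_e$, such that for $\lambda<\lambda_0$ and $T=T_c$ the thermal law of $\gamma/r$ converges to chordal SLE$_3$ as $r\to\infty$. The convergence holds in probability over the disorder, for the uniform distance between oriented curves modulo reparametrization.

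We need this only for polygons with axis-parallel sides. Let $\gamma_0$ be a simple polygonal arc joining the marked points through the interior of the domain. For $t>0$ put
\begin{equation}\label{phi}
\phi(\gamma)=\max\Big\{0,\;1-t^{-1}\sup_{z\in\gamma/r}\operatorname{dist}(z,\gamma_0)\Big\}.
\end{equation}
This is a bounded Lipschitz function of the curve. Moreover, SLE$_3$ stays in any given neighborhood of $\gamma_0$ with positive probability \cite{tube}. Hence
\begin{equation}\label{S}
\av{\phi(\gamma)}\longrightarrow g\quad\text{in probability, for some constant }g>0 .
\end{equation}

Our results, valid for every $0<\lambda<\lambda_0$ as $L\to\infty$, are
\begin{gather}
(E-\overline E)/s_L\longrightarrow{\cal N}(0,1)\quad\text{in distribution and with all moments},\label{R1}\\
A^{-1}\le\overline{c_L}\le A\,\frac{s_L}{L},\qquad \frac{s_{2L}}{2L}-\frac{s_L}{L}\longrightarrow0,\qquad s_L=o(L\ln L),\label{R2}\\
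\Var c_L\longrightarrow0,\qquad \overline{c_{2L}}-\overline{c_L}\longrightarrow0,\qquad\overline{c_L}=o(\ln L).\label{R3}
\end{gather}

\section{Influence of the boundary \label{III}}

From now on $r$ runs over the scales $r_k=2^k$. The largest effect of a boundary at distance $r$ on the energy of a bond is
\begin{equation}
\Delta_e(r)=u_e(r)-\min_\xi\av{\varepsilon_e}^\xi_{\Lambda_r(e)} .
\end{equation}
It is a spin version of the mixing rate of Duminil-Copin and Manolescu \cite{DCM}. By Eq.~(\ref{gin}) it is the oscillation of $\av{\varepsilon_e}^\xi_{\Lambda_r(e)}$ over $\xi$, and by the Markov property it decreases with $r$. We define
\begin{equation}
D(x;r)=\sum_{e\in\Lambda_r(x)}\Delta_e(r),\qquad b_p(r)=r^{-1}\|D(0;r)\|_p ,
\end{equation}
and show in this section that $b_p(r)\to0$. Three tools are needed.

The first is a covariance bound of the kind used in Refs.~\cite{CCFS,WA}. Let $\phi$ be any function of the spins. As a function of one coupling, $\av\phi$ has the form $(a+a'e^{2K_e})/(z+z'e^{2K_e})$ with $z,z'>0$. Its derivative therefore has a fixed sign, and varies by a factor of at most $e^{2(K_+-K_-)}$ over $[K_-,K_+]$. For any function $G$ of $K_e$ and an independent copy $K_e'$ we have
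\[
\Cov(G,K_e)=\tfrac12\,\overline{[G(K_e)-G(K_e')](K_e-K_e')}\ \ge\ v\min G' .
\]
We apply this with the other couplings fixed and then average over them. If $\partial\av\phi/\partial K_e\ge0$ for all values of the couplings, the result is
\begin{equation}\label{cov}
\Cov(\av\phi,K_e)\ \ge\ v\,e^{-2(K_+-K_-)}\;\overline{\partial\av\phi/\partial K_e}.
\end{equation}
In the other direction, for any $X$ and any set of $N$ bonds the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\sum_e\Cov(X,K_e)\le(Nv)^{1/2}\|X^\circ\|_2 .
\end{equation}

The second tool concerns $N$ variables $Y_i$ attached to the cells of a grid. Suppose that each depends only on the couplings within a fixed number of cell widths. They then split into a bounded number of classes of independent variables, and Rosenthal's inequality \cite{Rosenthal} yields, for $p\ge2$,
\begin{equation}\label{ros}
\Big\|\sum_iY_i^\circ\Big\|_p\le A\Big(N^{1/2}\max_i\|Y_i^\circ\|_2+N^{1/p}\max_i\|Y_i^\circ\|_p\Big).
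\end{equation}

The third tool is a mixing property for even functions, that is, functions invariant under a global spin flip. In the Appendix we deduce from Eq.~(\ref{S}) that there are a constant $\kappa>0$ and disorder events ${\cal M}_r$ with the following properties. The event ${\cal M}_r$ depends only on the bonds touching $\Lambda_{8r}\setminus\Lambda_r$, and its probability tends to one. On ${\cal M}_r$,
\begin{equation}\label{mix}
\av f^\xi_{\Lambda_{8r}}\ge\kappa\,\av f^{\xi'}_{\Lambda_{8r}}
\end{equation}
for all $\xi,\xi'$ and every even function $f\ge0$ of the spins in $\Lambda_r$.

We now compare plus boundary conditions in the three regions
\[
V_1=\Lambda_{3r},\qquad V_2=[-32r,32r]\times[-3r,32r],\qquad V_3=\Lambda_{32r}.
\]
For $i=1,2$ consider the model in $V_{i+1}$ with minus boundary spins, except for plus spins on a centered segment of length $4r$. For $i=1$ this segment lies on the bottom side, and $r\gamma_0$ consists of the other three sides of $[-2r,2r]\times[-3r,2r]$. For $i=2$ it lies on the top side, and $r\gamma_0$ consists of the other three sides of $[-2r,2r]\times[-2r,32r]$. Let $G_i=\av{\phi(\gamma)}$, with $t=1/2$ in Eq.~(\ref{phi}).

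For large $r$, whenever $\phi(\gamma)>0$ the plus side of $\gamma$ contains $\Lambda_{r+1}$ and is contained in $V_i$. Conditioning on $\gamma$ fixes a layer of plus spins along that side and imposes nothing else there. Hence $\av{\varepsilon_e\,|\,\gamma}\ge u_e(V_i)$ for $e\in\Lambda_r$. The unconditioned average is at most $u_e(V_{i+1})$, by Eq.~(\ref{gin}). Therefore
\begin{equation}
\frac{\partial G_i}{\partial K_e}=\Big\langle\phi(\gamma)\big[\av{\varepsilon_e\,|\,\gamma}-\av{\varepsilon_e}\big]\Big\rangle\ \ge\ G_i\,[u_e(V_i)-u_e(V_{i+1})]\ \ge\ 0 .
\end{equation}
By Eq.~(\ref{S}), the variable $G_i\in[0,1]$ converges in probability to a constant $g_i>0$, so $\|G_i^\circ\|_2\to0$. Equations (\ref{cov}) and (\ref{cs}) give
\begin{equation}\label{small}
\sum_{e\in\Lambda_r}\overline{G_i\,[u_e(V_i)-u_e(V_{i+1})]}\ \le\ A\,r\,\|G_i^\circ\|_2=o(r).
\end{equation}

To pass to arbitrary boundary spins, note that $f(\sigma)=u_e(V_1)-\av{\varepsilon_e}^\sigma_{V_1}$ is an even, nonnegative function of the spins in $\Lambda_{4r}$. On ${\cal M}_{4r}$, Eq.~(\ref{mix}) gives $\av f^\xi_{V_3}\le\kappa^{-1}\av f^+_{V_3}$ for all $\xi$. For $e\in\Lambda_r$ we have $V_1\subset V_3\subset\Lambda_{64r}(e)$, and so
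\begin{equation}\label{major}
\Delta_e(64r)\le u_e(V_1)-\min_\xi\av{\varepsilon_e}^\xi_{V_3}\le\kappa^{-1}[u_e(V_1)-u_e(V_3)] .
\end{equation}
Let ${\cal G}_r$ be the event that ${\cal M}_{4r}$ occurs and $G_i\ge g_i/2$ for $i=1,2$. Its probability tends to one. On ${\cal G}_r$ we combine Eqs.~(\ref{small}) and (\ref{major}). On its complement we use $\Delta_e(64r)\le\Delta_e(r)$ and the Cauchy--Schwarz inequality. This gives
\[
\sum_{e\in\Lambda_r}\overline{\Delta_e(64r)}\le o(r)+\operatorname{Prob}({\cal G}_r^c)^{1/2}\,r\,b_2(r).
\]
By translation invariance,
\begin{equation}\label{first}
b_1(64r)\le\eta(r)\,[1+b_2(r)],\qquad\eta(r)\to0 .
\end{equation}

It remains to bound high moments by the first one. Fix $p>2$ and let $m$ be a power of two. We cover $\Lambda_{mr}$ by at most $4m^2$ disjoint translates $\Lambda_r(x_i)$, so that $D(0;mr)\le\sum_iD(x_i;r)$. Separating the mean and using Eq.~(\ref{ros}), we find
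\begin{equation}
b_p(mr)\le4m\,b_1(r)+A\,b_2(r)+A\,m^{2/p-1}b_p(r),
\end{equation}
with $A$ independent of $m$. Choose $m$ so that the last coefficient is at most $1/4$. H\"older's inequality gives $b_2\le b_1^{\,a}\,b_p^{1-a}$ with $a=(p-2)/(2p-2)$. By Young's inequality the middle term is then at most $b_p/4$ plus a constant times $b_1$. Inserting Eq.~(\ref{first}), we obtain
\begin{equation}
b_p(mr)\le\tfrac12b_p(r)+A\,\eta(r/64)\,[1+b_p(r/64)].
\end{equation}
Once $A\eta\le1/4$, each new value is at most $1/4$ plus $3/4$ of the largest earlier value, so $b_p$ is bounded. Its upper limit is then at most half of itself. Since $b_p$ increases with $p$, we conclude that
\begin{equation}\label{key}
\lim_{r\to\infty}b_p(r)=0\qquad\text{for every }p\ge1 .
\end{equation}

\section{Internal energy \label{IV}}

It is convenient to work with $U=-E/T=\sum_fK_f\av{\varepsilon_f}$, and we begin with a lower bound on its width. For $f\ne e$, Eq.~(\ref{cov}) applies to $K_f\av{\varepsilon_f}$, whose derivative with respect to $K_e$ is $K_f\av{\varepsilon_e;\varepsilon_f}\ge0$. The term $f=e$ has derivative at least $\av{\varepsilon_e}\ge\tanh K_-$. Since $\av{\varepsilon_e;\varepsilon_e}\le1$, it follows that
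\[
\Cov(U,K_e)\ge A^{-1}\sum_f\overline{\av{\varepsilon_e;\varepsilon_f}} .
\]
Summing over the $2L^2$ bonds and using Eq.~(\ref{cs}), we get
\begin{equation}\label{low}
s_L\ge A^{-1}L\,\overline{c_L},\qquad \overline{c_L}\ge A^{-1}.
\end{equation}
The second inequality comes from the diagonal terms of $C$, because $0\le\av{\varepsilon_e}\le\tanh4K_+$.

Next we decompose $U$ into scales. Define $n$ by $8r_n\le L<16r_n$, and for $k\le n$ let
\begin{equation}
X_e^k=K_e\,u_e(r_k),\qquad U_k=\sum_eX_e^k .
\end{equation}
The variable $X_e^k$ depends only on the bonds touching $\Lambda_{r_k}(e)$. Hence, for large $L$,
\begin{equation}
\Var U_k=L^2\,\Gamma_k,\qquad\Gamma_k=\sum_{e:\,x_e=0}\ \sum_f\Cov(X_e^k,X_f^k),
\end{equation}
where $\Gamma_k$ can be computed on the infinite lattice and does not depend on $L$.

By the Markov property, $|X_e^{k+1}-X_e^k|\le K_+\Delta_e(r_k)$ and $|K_e\av{\varepsilon_e}-X_e^n|\le K_+\Delta_e(r_n)$. We divide the torus into at most $(L/r_k)^2$ rectangles with sides between $r_k$ and $2r_k$, called $k$-blocks. Each $k$-block contributes to $U_{k+1}-U_k$ a term of norm at most $K_+r_kb_p(r_k)$. By Eq.~(\ref{ros}),
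\[
\|(U_{k+1}-U_k)^\circ\|_p\le AL\,b_p(r_k).
\]
The number of $n$-blocks is bounded, so $\|U-U_n\|_p\le AL\,b_p(r_n)$. Thus
\begin{equation}\label{tail}
\|(U-U_k)^\circ\|_p\le AL\sum_{j=k}^nb_p(r_j),
\end{equation}
and, taking $p=2$,
\begin{equation}\label{slow}
\big|\Gamma_{k+1}^{1/2}-\Gamma_k^{1/2}\big|\le A\,b_2(r_k),\qquad
\Big|\frac{s_L}{TL}-\Gamma_n^{1/2}\Big|\le A\,b_2(r_n).
\end{equation}
Equations (\ref{key}), (\ref{low}) and (\ref{slow}) prove Eq.~(\ref{R2}). They also show that $\Gamma_k\ge A^{-1}$ for large $k$.

Since $\Gamma_k$ may diverge at an unknown rate, the high moments of a block must be compared with $\Gamma_k$ itself. We do this by a recursion familiar from limit theorems for mixing sequences \cite{Ibragimov}. For $p>2$ let
\begin{equation}
z_k=r_k^{-1}\sup_B\Big\|\sum_{e\in B}(X_e^k)^\circ\Big\|_p ,
\end{equation}
where $B$ runs over rectangles of the infinite lattice with at most $2r_k$ sites per side. The $X_e^k$ are increasing functions of independent couplings, so their covariances are nonnegative by the FKG inequality. As in Newman's treatment of associated fields \cite{Newman}, this gives $\Var\sum_{e\in B}X_e^k\le|B|\,\Gamma_k$.

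With $m=2^h$, cut a rectangle allowed at level $k+h$ into at most $m^2$ rectangles allowed at level $k$. Replacing $X^{k+h}$ by $X^k$ changes the centered sum by at most $2K_+m^2r_kb_p(r_k)$ in norm. Equation (\ref{ros}) then gives
\begin{equation}
z_{k+h}\le A\,\Gamma_k^{1/2}+A\,m^{2/p-1}z_k+2K_+m\,b_p(r_k).
\end{equation}
Fix $m$ so that the coefficient of $z_k$ is at most $1/2$, and iterate. The $b_p$ are bounded, and $\Gamma_{k-j}^{1/2}\le\Gamma_k^{1/2}+Aj$ by Eq.~(\ref{slow}). Hence, for large $k$,
\begin{equation}\label{z}
z_k\le A\,(1+\Gamma_k^{1/2})\le A\,\Gamma_k^{1/2}.
\end{equation}

Now fix an integer $l$ and put $k=n-l$. The normalized variable $U_k^\circ/(L\Gamma_k^{1/2})$ is a sum of at most $A4^l$ centered contributions $Y_i$, one from each $k$-block. By Eq.~(\ref{z}), $\|Y_i\|_p\le A2^{-l}$. Each $Y_i$ shares couplings with only a bounded number of the others. For such a sum of unit variance, Stein's method \cite{Ross} bounds the Wasserstein distance $d_W$ to the standard normal law by
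\begin{equation}
A\sum_i\overline{|Y_i|^3}+A\Big(\sum_i\overline{Y_i^4}\Big)^{1/2}\le A\,2^{-l}.
\end{equation}
The normalized versions of $U^\circ$ and $U_k^\circ$ differ by at most $2\|(U-U_k)^\circ\|_2/\|U^\circ\|_2$ in the norm $\|\cdot\|_2$. Using Eqs.~(\ref{low}) and (\ref{tail}), we arrive at
\begin{equation}\label{clt}
d_W\Big(\frac{E-\overline E}{s_L},\,{\cal N}(0,1)\Big)\le A\,2^{-l}+\frac{A}{\overline{c_L}}\sum_{j=n-l}^nb_2(r_j).
\end{equation}
We let first $L\to\infty$ and then $l\to\infty$. By Eq.~(\ref{key}) the distance tends to zero. Moreover, Eqs.~(\ref{tail}) and (\ref{z}) with $k=n$ show that $\|E^\circ\|_p/s_L$ is bounded for every $p$, so all moments converge as well. This proves Eq.~(\ref{R1}): the critical energy is asymptotically Gaussian.

\section{Specific heat \label{V}}

The specific heat involves pairs of bonds, so we also need to know how fast a pair correlation forgets the boundary. Let $F$ be an even function of the spins in $\Lambda_r(x)$. On the translate of ${\cal M}_r$, Eq.~(\ref{mix}) shows that the oscillation of $\av F^\xi_{\Lambda_{8r}(x)}$ over $\xi$ is at most $(1-\kappa)\osc F$. This average is itself an even function of the spins in $\Lambda_{16r}(x)$, so the argument can be repeated. For $R\ge r$ we obtain
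\begin{equation}\label{q}
\osc_\xi\av F^\xi_{\Lambda_R(x)}\le q_x(r,R)\osc F .
\end{equation}
Here $q_x(r,R)$ contains one factor $1-\kappa$ for each $i\ge0$ such that $16^{i+1}r\le R$ and the translate of ${\cal M}_{16^ir}$ occurs. An empty product equals one. These events are independent, and all but finitely many have probability at least $1/2$. Hence there is $\theta>0$ such that
\begin{equation}\label{qnorm}
\|q_x(r,R)\|_4\le A\,(r/R)^\theta .
\end{equation}

Let $d$ be the distance between $x_e$ and $x_f$ in the maximum norm. We assign the pair $(e,f)$ to class $j\ge1$ if $4r_j<d\le8r_j$, and to class $0$ if $d\le8$. On the torus only classes $j\le n$ occur. For a pair of class $j\ge1$ put
\begin{equation}
h_e(\sigma)=\av{\varepsilon_e}^\sigma_{\Lambda_{r_j}(e)}-u_e(r_j)\in[-\Delta_e(r_j),0],
\end{equation}
and define $h_f$ likewise. For class $0$ put $h_e=\varepsilon_e-1$, and read $\Delta_e(r_0)$ as $2$ in this section.

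For $j\ge1$ the two squares are conditionally independent given the spins outside them. In every class we thus have $\av{\varepsilon_e;\varepsilon_f}=\av{h_e;h_f}$ in any volume containing both squares, and
\begin{equation}\label{pair1}
|\av{\varepsilon_e;\varepsilon_f}|\le\Delta_e(r_j)\Delta_f(r_j).
\end{equation}
If $e\in\Lambda_{r_j}(x)$, then $h_e$, $h_f$ and $h_eh_f$ are even functions of the spins in $\Lambda_{16r_j}(x)$. Consider two Gibbs measures with the same couplings whose volumes both contain $\Lambda_R(x)$, where $R\ge16r_j$. Applying Eq.~(\ref{q}) to these three functions gives
\begin{equation}\label{pair2}
\big|\av{\varepsilon_e;\varepsilon_f}-\av{\varepsilon_e;\varepsilon_f}'\big|\le3\,q_x(16r_j,R)\,\Delta_e(r_j)\Delta_f(r_j).
\end{equation}

In analogy with $U_k$ we define
\begin{equation}
C_k=\sum_{(e,f)\text{ of class }j\le k-5}K_eK_f\,\av{\varepsilon_e;\varepsilon_f}^+_{\Lambda_{r_k}(e)},
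\end{equation}
so that $C_k=0$ for $k\le4$. In $C_{k+1}-C_k$ the classes $j\le k-5$ are bounded by Eq.~(\ref{pair2}) with $R=r_k/2$, and the new class $j=k-4$ by Eq.~(\ref{pair1}). By H\"older's inequality and Eq.~(\ref{qnorm}), the pairs of class $j$ with $e\in\Lambda_{r_j}(x)$ contribute a term whose norm $\|\cdot\|_2$ is at most
\begin{equation}
A\,2^{-\theta(k-j)}\,\Big\|\sum_{f\in\Lambda_{9r_j}(x)}\Delta_f(r_j)\Big\|_8^2\le A\,2^{-\theta(k-j)}\,r_j^2\,b_8(r_j)^2 .
\end{equation}
A $k$-block is covered by at most $A4^{k-j}$ such squares. Its total contribution therefore has norm at most $Ar_k^2w_k$, where
\begin{equation}
w_k=\sum_{j=0}^k2^{-\theta(k-j)}\,b_8(r_j)^2\longrightarrow0
\end{equation}
by Eq.~(\ref{key}). This contribution depends only on the couplings within distance $2r_k+1$ of the block. Equation (\ref{ros}) and the triangle inequality give, respectively,
\begin{equation}\label{cinc}
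\|(C_{k+1}-C_k)^\circ\|_2\le AL\,r_kw_k,\qquad\big|\overline{C_{k+1}}-\overline{C_k}\big|\le AL^2w_k .
\end{equation}
For $C-C_n$ we use Eq.~(\ref{pair2}) on the classes $j\le n-5$ and Eq.~(\ref{pair1}) on the remaining five. The same estimate gives $\|C-C_n\|_2\le AL^2w_n$. Summing over the scales, we find
\begin{equation}\label{cvar}
(\Var c_L)^{1/2}\le A\sum_{k=0}^n2^{k-n}w_k\longrightarrow0 .
\end{equation}
Finally, $\overline{C_k}/L^2$ does not depend on $L$. Hence $|\overline{c_{2L}}-\overline{c_L}|\le A(w_n+w_{n+1})$ and $\overline{c_L}\le A\sum_{k\le n}w_k$, which completes the proof of Eq.~(\ref{R3}). The distribution of the specific heat per site thus collapses onto its mean, even without division by that mean.

\section{Conclusions \label{VI}}

At the critical point of the weakly disordered square-lattice Ising ferromagnet, the sample-to-sample distribution of the internal energy is asymptotically Gaussian and the specific heat is self-averaging. Both statements concern the quantities measured on a periodic lattice, regular parts included. They rest on the interface theorem of Refs.~\cite{OA1,OA2}. The smallness of $\lambda$ enters only through Eq.~(\ref{S}), so they hold for any bounded, uniformly positive, nondegenerate bond distribution for which that equation is true.

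Since $\partial\overline E/\partial T=L^2\,\overline{c_L}$, Eq.~(\ref{low}) says that the width of the energy distribution is at least a fixed fraction of the linear response of its mean to a temperature shift $1/L$. This is the lattice counterpart, at $T_c$, of the lack of self-averaging found in Ref.~\cite{DHDW}, and regular terms cannot cancel it. Equation (\ref{R3}) also shows that weak disorder removes the $\ln L$ divergence of the pure specific heat.

We have not determined the slowly varying factor $s_L/L$, nor treated temperatures at a distance of order $1/L$ from $T_c$. If $\overline{c_L}\sim\ln\ln L$, as predicted in Ref.~\cite{DD}, then Eq.~(\ref{low}) gives $s_L\ge A^{-1}L\ln\ln L$, but our upper bound is only $o(L\ln L)$. Heuristically, $b_p(r)$ should behave like the mass renormalization factor of Ref.~\cite{DHDW}, that is, like $(\ln r)^{-1/2}$. A proof of such a bound would turn Eqs.~(\ref{clt}) and (\ref{cvar}) into explicit rates of convergence.

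\appendix

\section{Derivation of Eq.~(\ref{mix})}

For the pure model, comparisons such as Eq.~(\ref{mix}) are known to follow from crossing estimates \cite{DHN}, and they are used in Ref.~\cite{OA2}. Here we obtain the disordered version from Eq.~(\ref{S}) alone. All shapes below are fixed in units of $r$, and paths join nearest neighbors.

For a rectangle $R$, let ${\cal B}(R)$ be the increasing event that no path of minus spins in $R$ joins its two long sides. Let $\Omega$ be a simply connected polygon containing $R$ in its interior. Let $P_\Omega$ be the Gibbs measure with plus spins along one side of $\Omega$, called the entrance, and minus spins along the rest of its boundary. Choose $\gamma_0$ to run once through $R$ along its long axis. If $t$ is small, an interface with $\phi(\gamma)>0$ traverses $R$ lengthwise, and no minus path can cross it. By Eq.~(\ref{S}) there is $p_0>0$ such that
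\begin{equation}\label{bar}
P_\Omega({\cal B}(R))\ge p_0
\end{equation}
with disorder probability tending to one. We shall use this for twelve pairs $(\Omega,R)$ with $\Omega\subset\Lambda_{8r}\setminus\Lambda_r$. We define ${\cal M}_r$ as the event that all twelve bounds hold, with a common $p_0$, and assume from now on that it occurs.

Consider the annuli $W_1=\Lambda_{3r}\setminus\Lambda_{2r}$ and $W_2=\Lambda_{5r}\setminus\Lambda_{4r}$. Let ${\cal C}_i^+$ be the event that no minus path in $W_i$ joins its inner and outer layers, and let ${\cal C}_i^-$ be its image under a spin flip. The event ${\cal C}_i^+$ occurs if ${\cal B}(R)$ holds for the four overlapping rectangles that form the sides of $W_i$. Let $P^\xi$ be the Gibbs measure in $\Lambda_{8r}$, and let $\zeta$ denote a spin configuration in $\Lambda_r$. We claim that, for all $\xi$ and $\zeta$,
\begin{equation}\label{circ}
P^+({\cal C}_1^+\,|\,\zeta)\ge p_0^4,\qquad P^\xi({\cal C}_2^+\,|\,\zeta)+P^\xi({\cal C}_2^-\,|\,\zeta)\ge(p_0/2)^4 .
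\end{equation}

For the first bound, take for each side $R$ of $W_1$ a polygon $\Omega$ whose entrance lies on the boundary of $\Lambda_{8r}$. By monotonicity, $P^+(\cdot\,|\,\zeta)$ dominates $P_\Omega$ inside $\Omega$. Equation (\ref{bar}) and the FKG inequality give the result.

For the second bound, take the square $S=[-r/2,r/2]\times[13r/2,15r/2]$. A vertical minus crossing and a horizontal plus crossing of $S$ cannot coexist. Hence one of them is absent with probability at least $1/2$ under $P^\xi(\cdot\,|\,\zeta)$. Suppose first that it is the vertical minus crossing. For each side $R$ of $W_2$ choose $\Omega\supset S$ with the top side of $S$ as its entrance and the vertical sides of $S$ on its boundary, continuing from the bottom of $S$ to $R$.

Reveal the top row of $S$, the minus clusters in $S$ that touch it, and their neighbors in $S$. If the crossing is absent, every revealed site adjacent to the unrevealed part of $\Omega$ carries a plus spin. The conditional measure on that part then dominates $P_\Omega$ conditioned on all revealed sites being plus, and hence dominates $P_\Omega$. So ${\cal B}(R)$ has probability at least $p_0/2$, and the FKG inequality gives $P^\xi({\cal C}_2^+\,|\,\zeta)\ge(p_0/2)^4$. In the other case we reverse all spins and use four polygons whose entrance is the left side of $S$. This gives the same bound for ${\cal C}_2^-$, and proves Eq.~(\ref{circ}).

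The event ${\cal C}_i^+$ can be decided by revealing the outer layer of $W_i$, the minus clusters in $W_i$ that touch it, and their neighbors. When it occurs, the unrevealed interior has plus boundary conditions. This interior lies between $\Lambda_{2r}$ and $\Lambda_{3r}$ for $i=1$, and between $\Lambda_{4r}$ and $\Lambda_{5r}$ for $i=2$.

Let $\nu_V$ be the law of $\zeta$ under $\av{\cdot}_V^+$, and put $\nu=\nu_{\Lambda_{8r}}$. Take $\Lambda_{4r}\subset V\subset\Lambda_{8r}$. The measure $\av{\cdot}^+_V$ arises from $P^+$ by conditioning on an increasing event, so the ratio $\nu_V(\zeta)/\nu(\zeta)$ increases with $\zeta$. It therefore suffices to bound this ratio at $\zeta\equiv+$ and $\zeta\equiv-$. On ${\cal C}_1^+$ the unrevealed interior is contained in $V$, so monotonicity in the volume and Eq.~(\ref{circ}) give
\[
\nu(+)\ge P^+({\cal C}_1^+)\,\nu_V(+)\ge p_0^4\,\nu_V(+),\qquad
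p_0^4\,\nu(-)\le P^+(\zeta\equiv-,\ {\cal C}_1^+)\le\nu_V(-).
\]
Thus
\begin{equation}\label{ratio}
p_0^4\,\nu(\zeta)\le\nu_V(\zeta)\le p_0^{-4}\,\nu(\zeta)\quad\text{for all }\zeta .
\end{equation}

Finally, let $f\ge0$ be an even function of $\zeta$, let $\chi={\bf1}_{{\cal C}_2^+}+{\bf1}_{{\cal C}_2^-}$, and abbreviate $\av{\cdot}^\xi=\av{\cdot}^\xi_{\Lambda_{8r}}$. Since $f$ is even, plus and minus boundary conditions give it the same average. Exploring $W_2$ for each sign separately and applying Eq.~(\ref{ratio}), we get
\[
p_0^4\,\av\chi^\xi\,\nu(f)\le\av{f\chi}^\xi\le p_0^{-4}\,\av\chi^\xi\,\nu(f).
\]
By Eq.~(\ref{circ}), both $\av\chi^\xi$ and the conditional mean of $\chi$ given $\zeta$ lie between $(p_0/2)^4$ and $2$. It follows that
\begin{equation}
\frac{p_0^8}{32}\,\nu(f)\le\av f^\xi\le\frac{32}{p_0^8}\,\nu(f)
\end{equation}
for every $\xi$. This is Eq.~(\ref{mix}) with $\kappa=(p_0^8/32)^2$.

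\end{document}
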